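\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\varepsilon}
\newcommand\nn{\mathbf{n}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{Remarks}{Remarks}

\title[]{Quasi-periodic patches with and without holes for the surface quasi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth global patches of the inviscid surface quasi-geostrophic equation which are quasi-periodic in time with two frequencies. They exist arbitrarily close to the disc and to every annulus. The exponent of this equation is the one left out by the KAM results for the less singular and the more singular models. Our solutions come from a Lyapunov center theorem which holds near V-states of any size. Its proof uses invariant curves of a twist map as barriers in frequency, in place of a reduction to constant coefficients.
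\end{abstract}

\maketitle

\section{Introduction}
This paper is devoted to global solutions of the surface quasi-geostrophic (SQG) equation
\begin{equation}\label{sqg}
\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=-\nabla^\perp\psi,\qquad \psi(x)=\frac1{2\pi}\int_{\R^2}\frac{\theta(y)}{|x-y|}\,dy,
\end{equation}
where $\nabla^\perp=(-\partial_2,\partial_1)$. It governs the temperature on the boundary of a rapidly rotating stratified fluid. It is the member $\alpha=1$ of the family $(\mathrm{SQG})_\alpha$, defined by $\psi=(-\Delta)^{-1+\alpha/2}\theta$, in which $\alpha=0$ is the Euler equation.

A patch is a solution of the form $\chi_{D(t)}$. Smooth Euler patches stay smooth forever \cite{Che}. For $\alpha>0$ the Cauchy theory is local \cite{Rod,Gan}, and singularities have been produced for some values of $\alpha$ in several settings \cite{KRYZ,JZ,GP}. The simplest global patches are the V-states, which rotate rigidly. They were obtained by bifurcation from the disc in \cite{Bur} for $\alpha=0$, in \cite{HH} for $\alpha<1$ and in \cite{CCG1,CCG2} for $\alpha\geq1$. V-states with a hole were found in \cite{DHH} for $\alpha<1$ and by Renault \cite{Ren} for \eqref{sqg}. To recall the results for \eqref{sqg}, set
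\begin{gather*}
S_k\triangleq\frac2\pi\sum_{l=1}^{k-1}\frac1{2l+1},\qquad \Lambda_k(b)\triangleq\frac1{2\pi b}\int_0^{2\pi}\frac{\cos k\eta}{|1-be^{i\eta}|}\,d\eta,\qquad E_k\triangleq\Big(1+\frac1b\Big)S_k-(1+b^2)\Lambda_1,\\
\Omega_k^\pm(b)\triangleq\frac12\Big[\Big(1-\frac1b\Big)S_k+(1-b^2)\Lambda_1\Big]\pm\frac12\sqrt{E_k^2-4b^2\Lambda_k^2}.
\end{gather*}
For $m\ge2$, a branch $D_a$ of $m$-fold V-states of amplitude $a$ leaves the unit disc at the angular velocity $S_m$. When $E_m>2b\Lambda_m$, two branches leave the annulus $\mathbb A_b=\{b<|z|<1\}$, at $\Omega_m^\pm(b)$. This condition reads $b<b_m$, where $b_m\to1$ as $m\to\infty$. We write $D_{a,b}$ for the branch attached to $\Omega_m^+(b)$; see Proposition \ref{branch} for the normalization.

The next question is whether such waves can be superposed, so as to give global patches which change their shape. This is a problem of small divisors. For the Euler equation, quasi-periodic patches were constructed near ellipses \cite{BHM} and near annuli \cite{HHR}; see also \cite{FHM} for periodic motions near dipoles. For $(\mathrm{SQG})_\alpha$, they were constructed near the disc by Hassainia, Hmidi and Masmoudi \cite{HHM} for $\alpha$ in a Cantor subset of $(0,\frac12)$, and by G\'omez-Serrano, Ionescu and Park \cite{GIP} for $\alpha\in(1,2)$. Neither result covers the SQG equation itself, which is the case treated here.

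By a \emph{quasi-periodic patch with frequencies $(\omega,c)$} we mean a patch solution
\[
D(t)=e^{ict}\,\mathcal D(\omega t),\qquad t\in\R,
\]
where $\mathcal D$ is a $2\pi$-periodic family of bounded domains whose boundary is $C^\infty$ in space and time, $c/\omega$ is irrational, and the motion is not rigid. Our main result is the following.

\begin{theorem}\label{main}
Let $m\geq2$.
\begin{itemize}
\item[(1)] For every large enough multiple $n$ of $m$ there is $a_*>0$ such that the following holds for all $a_0\in(0,a_*)$ outside a countable set. There exist an interval $I$ centered at $a_0$ and, for small $\EE>0$, sets $\mathcal C_\EE\subset I$ with
\[\lim_{\EE\to0}|\mathcal C_\EE|=|I|,\]
such that for every $a\in\mathcal C_\EE$ the equation \eqref{sqg} has an $m$-fold simply connected quasi-periodic patch for which $\mathcal D$ stays $O(\EE)$-close to $D_a$ in every $C^l$ norm. Its frequencies tend to $(n(S_n-S_m),S_m)$ as $\EE\to0$ and then $a\to0$.
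\item[(2)] For every $b_0\in(0,b_m)$ outside a countable set and every large enough multiple $n$ of $m$, there is $a_*>0$ such that, for all $a\in(0,a_*)$ outside a countable set, the same conclusion holds for the doubly connected family $b\mapsto D_{a,b}$, with $I$ centered at $b_0$. The limiting frequencies are $(n(\Omega_n^+-\Omega_m^+),\Omega_m^+)$.
\end{itemize}
In particular, the disc and every annulus are $C^\infty$ limits of quasi-periodic SQG patches.
\end{theorem}

\begin{Remarks}
\begin{itemize}
\item In case (1) the boundary is, to leading order, the polar graph
\[r=1+a\cos m(\vartheta-ct)+\EE\cos\big(n(\vartheta-ct)-\omega t\big).\]
\item Theorem \ref{main} is deduced from Theorem \ref{center}, which applies to any family of symmetric V-states satisfying three spectral conditions. That theorem does not require the V-states to be nearly radial.
\item The works \cite{HHM,GIP} allow any finite number of frequencies. We obtain two, and the existence of tori of higher dimension for \eqref{sqg} remains open. We do not claim that our solutions are analytic or linearly stable.
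\end{itemize}
\end{Remarks}

Let us describe the proof. In a rotating frame we look for a time-periodic perturbation of a V-state. The linearized equation has the form
\[\partial_\tau h+\partial_s\big(W(\tau,s)\log|D_s|+U(\tau,s)+\dots\big)h=0 .\]
The usual strategy is to conjugate it to an equation with constant coefficients. Here a wave packet of frequency $\xi$ travels at a speed of order $\log\xi$. As $\xi$ increases it therefore meets infinitely many resonances with the time period, whatever the parameters are, and the term $U\partial_s$ which drives them is only a logarithm smaller than the main one. We leave these resonances untouched. In the variables $(s,\log\xi)$, the period map of the bicharacteristic flow is a nearly integrable twist map, so it has an invariant curve in every interval of $\log\xi$ of some fixed length. We quantize the region above such a curve into an operator which almost commutes with the linearized equation. These barriers show that the truncated inverse, as soon as it is polynomially bounded in $L^2$, cannot send low frequencies to high ones. The $L^2$ bound is obtained by excluding parameters, and at this point the logarithm helps, since it makes the small eigenvalues monotone. A Galerkin iteration then converges without tame estimates.

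The splitting into range and bifurcation equations follows Craig and Wayne \cite{CW}, and the variation of eigenvalues is used as in Berti and Bolle \cite{BB}. That KAM curves hinder quantum transport is known in physics \cite{GRR}. Our construction of the barriers combines the WKB method on invariant tori \cite{CdV} with the almost invariant subspaces of adiabatic theory \cite{Nen}.

We shall use the following notation.
\begin{itemize}
\item $\T=\R/2\pi\Z$, $D_s=-i\partial_s$, and $\PP$ removes the mean value in $s$.
\item $\Pi_N$ is the projector on the frequencies $|k|\le N$ in $s$. A function has \emph{degree} at most $N$ if it lies in the range of $\Pi_N$. Time frequencies are never truncated.
\item $O(N^{-\infty})$ denotes a quantity bounded by $C_KN^{-K}$ for every $K$.
\end{itemize}

\section{Boundary equations}
Let $D$ be bounded by $d\in\{1,2\}$ smooth curves, an outer one $z_1$ and possibly an inner one $z_2$, oriented counterclockwise. Put $\varsigma_1=1$, $\varsigma_2=-1$ and $\varsigma=\mathrm{diag}(\varsigma_j)$. The vector $\nn_j=-i\varsigma_j\partial_sz_j$ is normal to the boundary and points out of $D$. In the frame rotating with angular velocity $c$, the velocity is $-\nabla^\perp\Psi$ with $\Psi=\psi+c|x|^2/2$, and the patch equation is
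\begin{equation}\label{contour}
\partial_tz_j\cdot\nn_j=\varsigma_j\,\partial_s\big[\Psi(z_j)\big],\qquad 1\le j\le d .
\end{equation}
By Green's formula, smooth solutions of \eqref{contour} give weak solutions of \eqref{sqg}. The domain $D$ is a V-state with angular velocity $c$ when $\Psi$ is constant on each curve.

Fix $m\geq2$ and a smooth family of V-states $D_\mu$ with angular velocities $\Omega(\mu)$. We parametrize their boundaries by curves $z_{j,\mu}$ of constant speed $P_j(\mu)$, and we assume that
\[z_{j,\mu}(s+2\pi/m)=e^{2i\pi/m}z_{j,\mu}(s),\qquad z_{j,\mu}(-s)=\overline{z_{j,\mu}(s)}.\]
Near each curve we use the coordinates $Z_j(s,r)=z_{j,\mu}(s)+y_j(s,r)\nn_{j,\mu}(s)$. Here $y_j$ vanishes at $r=0$, increases with $r$, and is chosen so that $Z_j$ preserves area. Nearby curves are written $z_j(s)=Z_j(s,\rho_j(s))$. The vector $\dot Z_j(s)=\partial_rZ_j(s,\rho_j(s))$ then satisfies $\dot Z_j\cdot\nn_j=1$. If $\rho=\rho(\tau,s)$ has zero mean in $s$ and $\tau=\omega t$, the system \eqref{contour} becomes
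\[
\omega J\partial_\tau\rho+\PP G(\rho,\mu,c)=0,\qquad J\triangleq\varsigma\partial_s^{-1},\qquad G_j(\rho,\mu,c)\triangleq-\Psi(z_j).
\]
The left-hand side respects the symmetries which define the real Hilbert space
\[
\cH=\big\{\rho\in L^2(\T^2;\R^d):\ \PP\rho=\rho,\ \ \rho(-\tau,-s)=\rho(\tau,s)=\rho(\tau,s+2\pi/m)\big\}.
\]
We fix two nonzero trigonometric polynomials $e_0,e_1\in\cH$, such that $e_0$ does not depend on $\tau$ and $e_1$ contains only the time harmonics $\pm1$. Let $Q$ be the orthogonal projector on $\{e_0,e_1\}^\perp$. We set
\[\rho=\EE v,\qquad v=e_1+w,\quad w\in Q\cH,\qquad c=\Omega(\mu)+\EE\kappa,\qquad p=(\mu,\omega,\kappa).\]
The equation to be solved is then
\begin{equation}\label{F}
\cF(w,p)\triangleq J\partial_\tau v+\cG(v,p)=0,\qquad \cG(v,p)\triangleq\frac1{\EE\omega}\PP G\big(\EE v,\mu,\Omega(\mu)+\EE\kappa\big).
\end{equation}
Since $\PP G(0,\mu,\Omega(\mu))=0$, the map $\cG$ extends smoothly to $\EE=0$.

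\section{Tools}
\subsection{Moser's twist theorem}
Let $\beta_0=(\sqrt5-1)/2$. There is $c_0>0$ such that for every $\beta\in\beta_0+\Z$,
\begin{equation}\label{dioph}
|\ell+\beta k|\geq \frac{c_0}{1+|k|},\qquad (\ell,k)\in\Z^2\setminus\{0\}.
\end{equation}
We need the following case of the theorem of \cite{Mos}.

\begin{theorem}\label{moser}
For every $l\ge1$ there are $l'$ and $\delta>0$ with the following property. Consider a map
\[(y,x)\mapsto\big(y+2\pi\beta_0+x+f(y,x),\ x+g(y,x)\big),\qquad (y,x)\in\T\times[-1,1],\]
with $\|f\|_{C^{l'}}+\|g\|_{C^{l'}}\le\delta$, such that every closed graph $x=x(y)$ meets its image. Then there is an invariant curve $\vartheta\mapsto(\vartheta+u_1(\vartheta),u_2(\vartheta))$, with $\|u_1\|_{C^l}+\|u_2\|_{C^l}\le\frac1{10}$, on which the map acts as $\vartheta\mapsto\vartheta+2\pi\beta_0$.
\end{theorem}

\subsection{Function spaces}
We set $\cH_N=\Pi_NQ\cH$. We write $\|\cdot\|_2$ for the norm of $L^2(\T^2)$, and
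\[\|f\|=\sup_\tau\|f(\tau,\cdot)\|_{L^2(\T)}.\]
If $B$ is a box whose sides have length at least $\delta\in(0,1]$, then rescaling the standard interpolation inequality gives, on $\T^2\times B$,
\begin{equation}\label{interp}
\|f\|_{C^l}\le C_l\,\delta^{-l}\|f\|_{C^0}^{1/2}\|f\|_{C^{2l}}^{1/2}.
\end{equation}

\subsection{Special functions}
For $k\in\Z$ we have (see \cite{HH,Ren})
\[
\sigma(k)\triangleq\frac1{2\pi}\int_0^{2\pi}\frac{1-\cos k\eta}{|e^{i\eta}-1|}\,d\eta=\frac2\pi\sum_{l=0}^{|k|-1}\frac1{2l+1},
\]
so that $S_k=\sigma(k)-\sigma(1)$. By means of the digamma function, we extend $\sigma$ to a smooth even function on $\R$ which, for $|\xi|\geq1$, equals $\frac1\pi\log|\xi|$ plus a constant plus a symbol of order $-2$. We also recall from \cite{Ren} that
\[
\Lambda_k(b)=\frac{b^{k-1}}\pi\int_0^1x^{k-\frac12}(1-x)^{-\frac12}(1-b^2x)^{-\frac12}dx .
\]
Hence $\Lambda_k$ is positive, decreasing in $k$, analytic and increasing in $b$, and $\Lambda_k\to0$ in $C^1_{\rm loc}(0,1)$ as $k\to\infty$.

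\begin{lemma}\label{prime}
Let $f(k)=k(S_k-S_m)$. If $n$ is large enough, then $f(k)\neq\ell f(n)$ for all integers $k\geq m$ and $\ell\geq2$.
\end{lemma}
\begin{proof}
Assume that $f(k)=\ell f(n)$. Since $f$ is increasing and $f(k)\sim\frac k\pi\log k$, we have $k\geq3n/2$ for large $n$. By the prime number theorem there is a prime $q$ with $\max(k,2n)<q<2k$. It does not divide $k$, and it divides exactly one denominator in $\frac\pi2f(k)=k\sum_{l=m}^{k-1}\frac1{2l+1}$. So it divides the reduced denominator of $\frac\pi2f(k)$. It divides no denominator in $\frac\pi2f(n)$, which is a contradiction.
\end{proof}

\section{Regularity of the nonlinear functional}
\subsection{Structure of the differential}
In this subsection $\tau$ is frozen, $\rho$ is small in $C^1$, and $(\mu,\omega,c)$ stays in a compact set with $\omega>0$.

\begin{proposition}\label{struct}
The map $G$ is smooth from $C^{l+1}$ to $C^l$ for every $l$. For smooth $\rho$, its differential $A=D_\rho G$ is the symmetric operator
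\begin{equation}\label{A}
(Ah)_j(s)=\frac1{2\pi}\int_\T\frac{h_j(s)-h_j(s')}{|z_j(s)-z_j(s')|}ds'+V_j(s)h_j(s)-\frac1{2\pi}\sum_{j'\neq j}\int_\T\frac{h_{j'}(s')}{|z_j(s)-z_{j'}(s')|}ds',
\end{equation}
where $V_j$ is a smooth real function. Moreover, the following properties hold, with constants depending on finitely many derivatives of $\rho$.
\begin{itemize}
\item[(1)] For $|\xi|\geq1$, the block $A_{jj}$ has symbol $W\log|\xi|+U$ plus a symbol of order $-1$, where $W=(\pi|\partial_sz_j|)^{-1}$ and $U$ is real. The same holds after differentiation with respect to parameters. In particular, $A$ and these derivatives have norm $O(\log N)$ on $\Pi_NL^2$.
\item[(2)] The matrix of $A$ in the Fourier basis satisfies $|A_{kk'}|\le C_l\log(2+|k'|)(1+|k-k'|)^{-l}$ for every $l$.
\item[(3)] If $v$ and $h$ have degree at most $M$ and are bounded in $C^2$, and $\rho=\EE v$, then the constant in {\rm(2)} and the $C^l$ norms of $\cG(v,p)$ and $D_v\cG(v,p)h$ are $O(M^{l+5})$, uniformly in small $\EE$.
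\end{itemize}
\end{proposition}
\begin{proof}
Green's formula gives
\[
\psi(z_j(s))=\frac1{2\pi}\sum_{j'}\int_\T\frac{(z_{j'}(s')-z_j(s))\cdot\nn_{j'}(s')}{|z_{j'}(s')-z_j(s)|}ds'.
\]
The terms with $j'\ne j$ are not singular. For $j'=j$ and $s'=s+\eta$ with $|\eta|\le\pi$, the integrand equals $\mathrm{sgn}(\eta)\,q\cdot\nn_j(s+\eta)/|q|$, where $q=\int_0^1\partial_sz_j(s+x\eta)dx$ stays away from zero. This proves that $G$ is smooth.

For any variation $\delta z$ of the curves we have
\[
\delta\big[\psi(z_j(s))\big]=\frac1{2\pi}\sum_{j'}\int_\T\frac{(\delta z_{j'}(s')-\delta z_j(s))\cdot\nn_{j'}(s')}{|z_{j'}(s')-z_j(s)|}ds'.
\]
Indeed, for a regularized kernel this follows by subtracting the translation by $\delta z_j(s)$, and the bounded integrands pass to the limit. Taking $\delta z_j=h_j\dot Z_j$ we get \eqref{A}, with
\[
V_j(s)=\frac1{2\pi}\int_\T\frac{(\dot Z_j(s)-\dot Z_j(s'))\cdot\nn_j(s')}{|z_j(s)-z_j(s')|}ds'+\frac1{2\pi}\sum_{j'\ne j}\int_\T\frac{\dot Z_j(s)\cdot\nn_{j'}(s')}{|z_j(s)-z_{j'}(s')|}ds'-c\,z_j\cdot\dot Z_j .
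\]
This function is smooth, by the same use of difference quotients. Next, the function
\[K_j(s,s')\triangleq\frac{|e^{is}-e^{is'}|}{|z_j(s)-z_j(s')|}=\sum_{k_1,k_2}\widehat K(k_1,k_2)e^{i(k_1s+k_2s')}\]
is smooth and symmetric on $\T^2$, and $K_j(s,s)=|\partial_sz_j|^{-1}$. By the definition of $\sigma$, the symbol of $A_{jj}$ is
\[V_j(s)+\sum_{k_1,k_2}\widehat K(k_1,k_2)e^{i(k_1+k_2)s}\big(\sigma(\xi+k_2)-\sigma(k_2)\big).\]
The function $\sigma(\xi+k_2)-\sigma(\xi)$ is a symbol of order $-1$ whose seminorms grow polynomially in $k_2$. This gives (1). It also gives (2), with $C_l$ controlled by the $C^{l+3}$ norms of $K_j$, $V_j$ and the nonsingular kernels. Finally, (3) follows from these formulas by the chain rule and Bernstein's inequality.
\end{proof}

We write $A_\mu$ for the operator $A$ at $\rho=0$, $c=\Omega(\mu)$. Since the speed is constant, $A_\mu-\mathrm{diag}(P_j^{-1})\sigma(D_s)$ is bounded on every $H^l$.

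\subsection{Analytic branches of V-states}
At the annulus $\mathbb A_b$, the operator \eqref{A} acts on the frequencies $\pm k$ as the matrix
\[
\mathbf A_k(c)=\begin{pmatrix}S_k-b^2\Lambda_1-c&-b\Lambda_k\\-b\Lambda_k&S_k/b-\Lambda_1+c\end{pmatrix},
\]
in agreement with \cite{Ren}. Let $b<b_m$ and $k\ge m$, and let $x_k(b)$ be the smaller root of $x(E_k-x)=b^2\Lambda_k^2$. Then $\mathbf A_k(c)$ is singular exactly when $c$ equals
\begin{equation}\label{Om}
\Omega_k^+=S_k-b^2\Lambda_1-x_k\qquad\text{or}\qquad\Omega_k^-=-S_k/b+\Lambda_1+x_k .
\end{equation}
The number $E_k$ increases with $k$ and decreases with $b$. Therefore $x_k$ decreases with $k$, and $x_k'(b)>0$. In particular $\Omega_k^+$ increases and $\Omega_k^-$ decreases with $k$. The kernel of $\mathbf A_k(\Omega_k^+)$ is spanned by $e^{(k)}=(b\Lambda_k,x_k)$, and $\varsigma e^{(k)}\cdot e^{(k)}>0$ because $x_k<b\Lambda_k$. To treat the disc at the same time, we put in that case $\mathbf A_k(c)=S_k-c$, $\Omega_k^+=S_k$ and $e^{(k)}=1$.

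The branches below are those of \cite{CCG1,Ren}, up to a dilation and a change of parameters. We give a proof because we need their analytic dependence on the parameters.

\begin{proposition}\label{branch}
For small $a$ there are $m$-fold V-states $D_a$ and $D_{a,b}$, $b<b_m$, bounded by even polar graphs $r=R_j(\vartheta)$, such that the $R_j$ and $\Omega$ are real analytic in all the variables. They reduce to the disc and to $\mathbb A_b$ at $a=0$, their first variation in $a$ is $h=e^{(m)}\cos m\vartheta$, and $\Omega=\Omega_m^++O(a^2)$.
\end{proposition}
\begin{proof}
Let $\|f\|_0$, $\|f\|_Y$ and $\|f\|_X$ be the $\ell^1$ norms of $\widehat f(k)$ with weights $e^{|k|}$, $e^{|k|}(1+|k|)$ and $e^{|k|}(1+|k|)\log(2+|k|)$. Put $\delta=R(\vartheta+\eta)-R(\vartheta)$ and $q=\delta/|e^{i\eta}-1|$. Comparing $\{r<R(\vartheta)\}$ with the disc through a given boundary point, we see that its potential at that point is
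\[
\frac2\pi R+\frac1{2\pi}\int_{-\pi}^\pi q\int_0^1\frac{R+x\delta}{\sqrt{x^2q^2+R(R+x\delta)}}\,dx\,d\eta .
\]
Let $R=R_0+f$ with $R_0>0$ constant. The multiplier sending $f$ to $q$ is bounded by $\min(|k|,\pi/|\eta|)$. Hence $\sup_\eta\|q\|_0\le\|f\|_Y$ and $\int\|q\|_Yd\eta\le C\|f\|_X$. Since
\[\|f_1\cdots f_n\|_Y\le\sum_l\|f_l\|_Y\prod_{l'\ne l}\|f_{l'}\|_0,\]
the power series of the integrand in $(f,\delta,q)$ defines an analytic map from a small ball of $X$ into $Y$. The interaction of two different curves is an integral in $\eta$ of analytic functions of $R_j(\vartheta)$ and $R_{j'}(\vartheta+\eta)$. It is analytic as well, because $Y$ is an algebra.

Now restrict to even, $m$-fold functions with zero mean. The linearization of $\PP\Psi=0$ at the radial state, with $c=\Omega_m^+$, is given by the matrices $\mathbf A_k(\Omega_m^+)$, $k\in m\N^\star$, acting on $h=(\delta R_1,-b\,\delta R_2)$. Only $k=m$ is singular, and the inverses of the other matrices are $O(1/\log k)$. Transversality holds since $\varsigma e^{(m)}\cdot e^{(m)}\ne0$. As in \cite{CR}, we divide the equation by $a$ and apply the implicit function theorem, here in its analytic form. The rotation by $\pi/m$ changes $a$ into $-a$, so $\Omega$ is even in $a$.
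\end{proof}

\section{Study of the linearized operator}
\subsection{Spectral assumptions}
The linearization of \eqref{F} is the symmetric operator
\[T(w,p)=J\partial_\tau+\omega^{-1}\PP A,\]
where $A$ is evaluated at $\rho=\EE v$. Its compression $T_N=\Pi_NQTQ\Pi_N$ is self-adjoint on $\cH_N$, with compact resolvent. For $\EE=0$ we have
\[\cF=T_0v+\kappa\omega^{-1}g_\mu,\qquad T_0=J\partial_\tau+\omega^{-1}\PP A_\mu,\qquad g_{\mu}=-\tfrac12\PP\big(|z_{j,\mu}|^2\big)_j.\]
Fix $p_0=(\mu_0,\omega_0,0)$ with $\omega_0>0$. Our first assumption is the absence of resonances.
\begin{itemize}
\item[(H1)] At $p_0$, the only $w\in Q\cH$ with $QT_0w=0$ in the sense of distributions is $w=0$.
\end{itemize}
The operator $QT_0Q$ preserves each pair $\pm\ell$ of time harmonics. On each such block it is Fredholm of index zero from $\{f\in H^l:\sigma(D_s)f\in H^l\}$ to $H^l$, for every $l\geq0$. So, for $\EE=0$ and $p$ near $p_0$, the equation $Q\cF=0$ has a unique solution $w_*(p)$ with harmonics $|\ell|\le1$, and this solution is smooth in $(\tau,s,p)$. Let $\Phi_*(p)\in\R^2$ consist of the scalar products of $\cF(w_*(p),p)|_{\EE=0}$ with $e_0$ and $e_1$.
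\begin{itemize}
\item[(H2)] $\Phi_*(p_0)=0$, and $\partial_{(\omega,\kappa)}\Phi_*(p_0)$ is invertible.
\end{itemize}
The zeros of $\Phi_*$ then form a curve $p_*(\mu)=(\mu,\omega_*(\mu),\kappa_*(\mu))$, and $\omega_*(\mu)$ is a frequency of the linearized flow at $D_\mu$. Moreover $g_{\mu_0}\ne0$, so $D_{\mu_0}$ is not radial.
\begin{itemize}
\item[(H3)] The numbers $(P_j\omega_*)'(\mu_0)$, $1\le j\le d$, are nonzero and have the same sign, and $(\Omega/\omega_*)'(\mu_0)\neq0$.
\end{itemize}

\begin{theorem}\label{center}
Assume {\rm(H1)--(H3)}. There are an interval $I$ centered at $\mu_0$ and, for small $\EE>0$, sets $\mathcal C_\EE\subset I$ with $|\mathcal C_\EE|\to|I|$ as $\EE\to0$, such that the following holds. For every $\mu\in\mathcal C_\EE$, the equation \eqref{F} has a smooth solution $(w,p)$, $p=(\mu,\omega,\kappa)$, which defines a quasi-periodic patch. As $\EE\to0$, we have $p-p_*(\mu)\to0$ and $w-w_*(p_*(\mu))\to0$ in $C^\infty$, uniformly in $\mu$.
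\end{theorem}

In the rest of this section $p$ is close to $p_0$, $\EE$ is small, and $C_0$ is a given constant.

\subsection{Barriers}
We set $\cL=\partial_\tau+\omega^{-1}\varsigma\partial_sA$, so that $T=J\cL$. The next lemma is the heart of the proof. It uses none of the assumptions (H1)--(H3).

\begin{lemma}\label{barrier}
There are an integer $r\geq5$ and constants $\Gamma,M_0$ such that the following holds when $w\in Q\cH$ is smooth, $\|w\|_{C^r(\T^2)}\le C_0$ and $M\ge M_0$. There is a periodic $C^1$ family $X(\tau)$ of operators on $L^2(\T)^d$ which preserves $\cH$ and satisfies, in operator norm,
\[
\Pi_MX=X\Pi_M=0,\qquad 1-X=\Pi_{\Gamma M}(1-X)\Pi_{\Gamma M},\qquad\|X\|\le M,\qquad\|[\cL,X]\|\le M^{-25}.
\]
\end{lemma}

\begin{proof}
The blocks $A_{jj'}$ with $j\neq j'$ have smooth kernels. Their contribution to the commutator is smaller than any prescribed power of $M^{-1}$, if $r$ is large. So we may treat each curve separately. Reversing time when $j=2$ and absorbing $\omega$ into $A$, we may assume that $\cL=\partial_\tau+\partial_sA$ is scalar.

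It suffices to construct a complex operator $X_+$, with $\|[\cL,X_+]\|=O(M^{-26})$, which is $0$ on the frequencies $k\le M$ and the identity on $k>\Gamma M$, on both sides. We then add its complex conjugate, and average over the finite group generated by $s\mapsto s+2\pi/m$ and $(\tau,s)\mapsto(-\tau,-s)$. These symmetries commute or anticommute with $\cL$.

Put $h=1/M$. We write $f=\cO(\delta)$ if $f$ and its derivatives, up to a large fixed order, are bounded by $C\delta(\log M)^C$. The proof consists of finitely many operations, each of which costs finitely many derivatives. This determines $r$.

\smallskip
\emph{Step 1: an invariant torus.} Consider the Hamiltonian $H(\tau,s,\xi)=\xi(W\log\xi+U)$ for $\xi>0$. Let $y=Y(\tau,s)$ be the diffeomorphism of $\T$ such that $Y(\tau,0)=0$ and $\varpi\triangleq W\partial_sY$ depends only on $\tau$. With $\xi=e^\lambda\partial_sY$, Hamilton's equations become
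\[\dot y=\varpi(\lambda+1)+U_0(\tau)+\partial_yF,\qquad\dot\lambda=-\partial_y^2F .\]
Here $F$ is periodic and $U_0+\partial_yF=\varpi\log\partial_sY+U\partial_sY+\partial_\tau Y$. For $\beta\in\beta_0+\Z$, define $L$ by
\[2\pi\beta=\int_0^{2\pi}\big(\varpi(L+1)+U_0\big)d\tau .\]
We can choose $\beta$ so that $L-\log M$ is bounded and larger than any prescribed constant. For bounded $\lambda-L$ we have $\dot y=\varpi L+O(1)$. Thus the variables $y'=y-F/(\varpi L)$ and $\lambda'=\lambda+\partial_yF/(\varpi L)$ satisfy
\[\dot y'=\varpi(\lambda'+1)+U_0+O(1/L),\qquad\dot\lambda'=O(1/L),\]
where the errors are measured in $C^{l'}$ with respect to $(y',\lambda')$. In the variables $y'$ and $x=(\lambda'-L)\int_0^{2\pi}\varpi$, the period map has the form required in Theorem \ref{moser}, with $f,g=O(1/L)$. It has the intersection property because it preserves $\oint\xi\,ds$.

Let $\gamma$ be the resulting invariant curve. The image of $\gamma(\vartheta-\beta\tau)$ by the flow from time $0$ to time $\tau$ is a periodic function of $(\tau,\vartheta)$. For $0\le\tau\le2\pi$ the flow is $C^1$-close to a shear of slope at most $1$, so this torus is a graph over $(\tau,s)$. We obtain a function $\xi=\Xi(\tau,s)$ and a periodic family of diffeomorphisms $\vartheta=\Theta(\tau,s)$ such that
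\begin{equation}\label{torus}
\partial_\tau\Xi+\partial_s\big[H(\tau,s,\Xi)\big]=0,\qquad\partial_\tau\Theta+\beta_1\partial_s\Theta=\beta,\qquad\beta_1\triangleq(\partial_\xi H)(\tau,s,\Xi).
\end{equation}
Moreover $h\Xi=\cO(1)$, $\Theta=\cO(1)$ and $\partial_s\Theta\geq1/C$. By the choice of $\beta$ we may assume that $4M\le\Xi\le\Gamma M/3$.

The mean of $\Xi$ in $s$ does not depend on $\tau$. Let $\xi_0$ be its fractional part and let $\varphi=\int_0^s(\Xi-\xi_0)\,ds'$. Then $e^{i\varphi}$ is a function on $\T^2$, and
\begin{equation}\label{HJ}
3M\le\partial_s\varphi\le\Gamma M/3,\qquad\partial_\tau\varphi+H(\tau,s,\partial_s\varphi)=E(\tau)+\cO(1),
\end{equation}
where $E(\tau)=H(\tau,0,\Xi(\tau,0))$.

\smallskip
\emph{Step 2: conjugation near the torus.} We call a family of operators \emph{smoothing of size $\delta$} if its kernel is $\cO(\delta)$. We call it \emph{regular of size $\delta$} if its $l$-th derivative in $\tau$ maps $H^{l_1+l+2}$ to $H^{l_1}$ with norm at most $C\delta(\log M)^C$, for $l$ and $|l_1|$ up to a large fixed order. The product of a regular and a smoothing family is smoothing, and the sizes multiply. Let $\Pi_+$ be the projector on the frequencies $k\ge0$.

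Let $\chi$ be a smooth cut-off supported in $[\frac14,4\Gamma]$ and equal to $1$ on $[\frac12,2\Gamma]$. Consider the self-adjoint operator
\[B=D_s^{1/2}\chi(hD_s)\,A\,\chi(hD_s)D_s^{1/2}.\]
By Proposition \ref{struct}, its symbol is $\mathfrak b=\chi(h\xi)^2H+\cO(1)$, where derivatives are taken in $(\tau,s,h\xi)$, and it has compact support in $h\xi$. We may therefore write $\mathfrak b=h^{-1}\int_\R\widehat{\mathfrak b}(\tau,s,y)e^{ih\xi y}dy$, where $\widehat{\mathfrak b}$ is $\cO(1)$ and decays like a large power of $|y|^{-1}$. Then
\[
e^{-i\varphi}B(e^{i\varphi}f)(s)=h^{-1}\int_\R\mathfrak c(\tau,s,y)f(s+hy)\,dy,\qquad\mathfrak c=\widehat{\mathfrak b}\,e^{i\varphi(s+hy)-i\varphi(s)}.
\]
We have $\mathfrak c=\cO(1)$ and $\mathfrak c-\widehat{\mathfrak b}e^{ihy\partial_s\varphi}=\cO(h)$, both with a similar decay in $y$. Consequently
\[h^{-1}\int\mathfrak c\,dy=H(\tau,s,\partial_s\varphi)+\cO(1),\qquad i\int y\,\mathfrak c\,dy=\beta_1+\cO(h).\]
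Expanding $f(s+hy)$ to first order and using \eqref{HJ}, we get
\begin{gather*}
e^{-i\varphi}(\partial_\tau+iB)e^{i\varphi}=\partial_\tau+\beta_1\partial_s+iE(\tau)+g+\mathcal R_0,\\
\mathcal R_0=i\int_\R\mathfrak c\,\mathfrak m_y(D_s)\,dy+g_1\partial_s,\qquad\mathfrak m_y(k)=h^{-1}(e^{ihyk}-1-ihyk),
\end{gather*}
with functions $g=\cO(1)$ and $g_1=\cO(h)$. Since $|\mathfrak m_y(k)|\le hy^2k^2$, the operator $\mathcal R_0$ is regular of size $h$. The projector $\Pi_+$ commutes with Fourier multipliers, and its commutator with a smooth function is smoothing. So $[\Pi_+,\mathcal R_0]$ is smoothing of size $h$.

The operator $\beta_1\partial_s+g+\mathcal R_0$ is skew-adjoint. Adding its adjoint and applying the sum to the function $1$, we find $\operatorname{Re}g=\frac12\partial_s\beta_1+\cO(h)$. We move this last error into $\mathcal R_0$. By \eqref{torus}, the unitary map $f\mapsto(\partial_s\Theta)^{1/2}f\circ\Theta$ conjugates $\partial_\tau+\beta_1\partial_s+\frac12\partial_s\beta_1$ to $\partial_\tau+\beta\partial_\vartheta$. By \eqref{dioph} there is a real function $\zeta=\cO(1)$ such that $(\partial_\tau+\beta\partial_\vartheta)\zeta+\operatorname{Im}g\circ\Theta^{-1}$ is constant. Setting $\mathcal Vf=(\partial_s\Theta)^{1/2}(e^{i\zeta}f)\circ\Theta$, we arrive at
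\[
\mathcal V^{-1}e^{-i\varphi}(\partial_\tau+iB)e^{i\varphi}\mathcal V=\mathcal T+\mathcal R,\qquad\mathcal T=\partial_\tau+\beta\partial_\vartheta+i\widetilde E(\tau),\qquad\mathcal R=\mathcal V^{-1}\mathcal R_0\mathcal V .
\]
If exactly one of $k,k'$ is negative, the derivative of the phase $k'\Theta-ks$ has modulus at least $(|k|+|k'|)/C$. Integration by parts thus shows that $[\Pi_+,\mathcal V]$ is smoothing of size $1$, and likewise for $\mathcal V^{-1}$. Hence $\mathcal R$ is regular of size $h$, and $[\Pi_+,\mathcal R]$ is smoothing of size $h$.

\smallskip
\emph{Step 3: an almost invariant projector.} We split operators into their diagonal and off-diagonal blocks with respect to $\Pi_+$. On the matrix element $(k,k')$ with time harmonic $\ell$, the commutator with $\mathcal T$ acts as multiplication by $i(\ell+\beta(k-k'))$. In the off-diagonal blocks we have $k\ne k'$. By \eqref{dioph}, this commutator can be inverted on off-diagonal smoothing families without changing their size. Starting from $\mathcal Y_0=1$, we define for $1\le l\le30$
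\[
\mathcal Z_l=(\mathcal R\mathcal Y_{l-1})^{\rm diag},\qquad[\mathcal T,\mathcal Y_l]=-(\mathcal R\mathcal Y_{l-1})^{\rm off}+\sum_{l_1=1}^{l-1}\mathcal Y_{l_1}\mathcal Z_{l-l_1}.
\]
By induction, $\mathcal Y_l$ is off-diagonal and smoothing of size $h^l$, and $\mathcal Z_l$ is diagonal and regular of size $h^l$. The sums $\mathcal Y=\sum_{l\ge0}\mathcal Y_l$ and $\mathcal Z=\sum_{l\ge1}\mathcal Z_l$ satisfy $(\mathcal T+\mathcal R)\mathcal Y=\mathcal Y(\mathcal T+\mathcal Z)$, up to a smoothing error of size $h^{31}$. Since $\Pi_+$ commutes with $\mathcal T+\mathcal Z$, the operator
\[X_1=e^{i\varphi}\mathcal V\mathcal Y\,\Pi_+\,\mathcal Y^{-1}\mathcal V^{-1}e^{-i\varphi}\]
satisfies $\|[\partial_\tau+iB,X_1]\|=O(h^{30})$. It has the form $e^{i\varphi}(\Pi_++\mathcal S)e^{-i\varphi}$, with $\mathcal S$ smoothing of size $1$.

\smallskip
\emph{Step 4: cut-off.} Let $\pi_-,\pi_0,\pi_+$ be the projectors on $k\le M$, on $M<k\le\Gamma M$ and on $k>\Gamma M$. By \eqref{HJ} and integration by parts, the $k$-th Fourier coefficient of $e^{i\varphi}$ is bounded by a large negative power of $M+|k|$ when $k\le2M$ or $k\ge2\Gamma M/3$. Also, $\mathcal S$ is negligible on the frequencies $|k|>M$. It follows that
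\[\pi_-X_1,\quad X_1\pi_-,\quad\pi_+(1-X_1),\quad(1-X_1)\pi_+\]
are $O(h^{30})$, together with their time derivatives. So $X_2=\pi_++\pi_0X_1\pi_0$ satisfies $\|[\partial_\tau+iB,X_2]\|=O(h^{28})$. We put
\[X_+=D_s^{1/2}X_2D_s^{-1/2},\qquad\cL_1=\partial_\tau+iD_s\chi(hD_s)A\chi(hD_s).\]
The commutator $[\cL_1,X_+]$ is the conjugate of $[\partial_\tau+iB,X_2]$ by $D_s^{1/2}$. It involves only frequencies comparable to $M$, so it is $O(h^{28})$.

Finally, consider the matrix elements $(k,k')$ of $\cL-\cL_1$. They vanish when $k,k'\in[M/2,2\Gamma M]$. They do not contribute to the commutator with $X_+$ when $k,k'\le M$ or $k,k'>\Gamma M$. For all the other pairs we have $|k-k'|\ge(M+|k|+|k'|)/C$. Proposition \ref{struct}(2) then gives $\|[\cL-\cL_1,X_+]\|=O(h^{28})$.
\end{proof}

\subsection{Localization of the inverse}
We say that a function $f$, depending on $N$, is \emph{localized below $N^x$} if $\|(1-\Pi_{N^x})f\|=O(N^{-\infty})$.

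\begin{lemma}\label{local}
Let $N$ be large, and let $w$ be smooth, of degree at most $N^{1/2}$, with $\|w\|_{C^r}\le C_0$. Assume that $\|T_N^{-1}\|_{L^2\to L^2}\le2N^9$. Then $\|T_N^{-1}f\|\le CN^{11}\|f\|$ for $f\in\cH_N$. If moreover $\|f\|\le1$ and $f$ is localized below $N^x$, with $\frac23\le x<x'<1$, then $T_N^{-1}f$ is localized below $N^{x'}$.
\end{lemma}
\begin{proof}
Let $u=T_N^{-1}f$. Then $\Pi_NTu-f$ is a combination of $e_0$ and $e_1$ with coefficients $O(\|u\|_2)$. Hence $\|\partial_\tau u\|_2\le CN^{11}\|f\|_2$, which gives the first claim.

For the second claim we may now assume that $f$ has degree at most $N^x$. Let $N^x\le M\le N/\Gamma$, and let $X$ be the barrier at scale $M$. It commutes with $\Pi_N$, and $Xu\in\cH_N$. The function $\Pi_N\cL u$ has degree at most $M$, so $X$ annihilates it. Therefore
\[T_NXu=Q\Pi_NJ[\cL,X]u .\]
Since $M\ge N^{2/3}$ and $w$ has degree at most $N^{1/2}$, parts (2) and (3) of Proposition \ref{struct} give
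\[[\cL,X]\Pi_{M/2}=-\omega^{-1}X(1-\Pi_M)\varsigma\partial_sA\,\Pi_{M/2}=O(N^{-\infty}).\]
We deduce that
\[
\|(1-\Pi_{\Gamma M})u\|_2\le\|Xu\|_2\le2N^9M^{-25}\|(1-\Pi_{M/2})u\|_2+O(N^{-\infty}).
\]
The factor $2N^9M^{-25}$ is less than $N^{-1}$. We apply this inequality $K$ times, multiplying $M$ by $2\Gamma$ each time. As $K$ is arbitrary, $\|(1-\Pi_{N^{x'}})u\|_2=O(N^{-\infty})$. Interpolation with the bound on $\partial_\tau u$ gives the same estimate in the norm $\|\cdot\|$.
\end{proof}

\subsection{Monotonicity of the eigenvalues}
\begin{lemma}\label{measure}
Assume {\rm(H1)--(H3)}. There is $\delta>0$ such that the following holds for $\EE\le\delta$ and $N\ge1/\delta$. Let $p(\mu)=(\mu,\omega(\mu),\kappa(\mu))$ and $w(\mu)$ be smooth on an interval $I'\subset[\mu_0-\delta,\mu_0+\delta]$. Suppose that $\|p-p_*\|_{C^1}\le\delta$, and that $w$ and $\partial_\mu w$ are bounded by $C_0$ in $C^r(\T^2)$. Then
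\[\big|\big\{\mu\in I':\ \|T_N(w(\mu),p(\mu))^{-1}\|_{L^2\to L^2}>N^9\big\}\big|\le N^{-6},\]
where the norm is infinite if $T_N$ is not invertible.
\end{lemma}
\begin{proof}
Up to a form bounded in $L^2$, the quadratic form of $\frac d{d\mu}T_N$ is, by \eqref{A},
\[\frac1{4\pi}\sum_j\iiint\frac{d}{d\mu}\Big(\frac{K_j(s,s)}\omega\Big)\frac{|\phi_j(\tau,s)-\phi_j(\tau,s')|^2}{|e^{is}-e^{is'}|}\,ds\,ds'\,d\tau .\]
Indeed, replacing $K_j(s,s')$ by $K_j(s,s)$ produces a bounded kernel. For small $\delta$, the derivative in the integrand is uniformly close to $(1/(P_j\omega_*))'(\mu_0)$. By (H3), for one fixed choice of sign,
\begin{equation}\label{mono}
\pm\Big\langle\frac{dT_N}{d\mu}\phi,\phi\Big\rangle\ge c_1\langle\sigma(D_s)\phi,\phi\rangle-C_1\|\phi\|_2^2,
\end{equation}
with $c_1,C_1>0$ independent of $\delta$.

We claim that, for small $\delta$, the right-hand side is at least $1$ whenever $T_N\phi=\lambda\phi$, $\|\phi\|_2=1$ and $|\lambda|\le\delta$. If not, there is a sequence of such eigenfunctions, with $\delta\to0$, along which $\langle\sigma(D_s)\phi,\phi\rangle$ is bounded. Since $\sigma(k)\to\infty$, the tails $(1-\Pi_R)\phi$ are uniformly small for large $R$. For fixed $R$, the equation bounds $\partial_\tau\Pi_R\phi$ in $L^2$. So a subsequence converges in $L^2$. Its limit has norm $1$, lies in $Q\cH$, and is annihilated by $QT_0$ at $p_0$. This contradicts (H1).

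The operators $T_N$ form a smooth family of bounded perturbations of a fixed self-adjoint operator with compact resolvent. Label their eigenvalues continuously, in increasing order. Each eigenvalue is Lipschitz in $\mu$, and its derivative equals, almost everywhere, $\langle\frac{dT_N}{d\mu}\phi,\phi\rangle$ for a normalized eigenfunction $\phi$; see \cite{Kato}. By \eqref{mono} and the claim, the eigenvalues can cross $[-\delta,\delta]$ in only one direction, and do so with speed at least $1$. Each of them thus belongs to $[-N^{-9},N^{-9}]$ for a set of $\mu$ of measure at most $2N^{-9}$.

Finally, $T_N$ extended by zero on $e_0,e_1$ differs from $J\partial_\tau$ on $\Pi_N\cH$ by an operator of norm $O(\log N)$. The eigenvalues of $J\partial_\tau$ are the numbers $\pm\ell/k$ with $0<|k|\le N$. Hence at most $CN^2\log N$ eigenvalues of $T_N$ can approach zero, and the lemma follows.
\end{proof}

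\section{Proof of the main results}
\subsection{Proof of Theorem \ref{center}}
We fix $C_0$ large in terms of the $C^{r+1}$ norm of $w_*$ and the $C^1$ norm of $p_*$ near $p_0$, and we put $C_*=4+|p_*'(\mu_0)|$. Let $I=[\mu_0-\delta_1,\mu_0+\delta_1]$, and let $B$ be the product of $I$ with the square of center $(\omega_0,0)$ and half-side $C_*\delta_1$. We take $\delta_1$ so small that Lemma \ref{measure} applies on $I$, and that $\partial_{(\omega,\kappa)}\Phi_*$ is close on $B$ to its value at $p_0$. Set
\[N_0=|\log\EE|,\qquad N_{\nu+1}=N_\nu^2 .\]

We construct nested finite families $\mathcal I_\nu$ of closed intervals with disjoint interiors, with $\mathcal I_0=\{I\}$. To each $I'\in\mathcal I_\nu$ we attach a box $B'$, the product of $I'$ with a square, and a smooth map $w_\nu:B'\to\cH_{N_\nu}\cap C^\infty$. Let $\Phi_\nu(p)$ consist of the scalar products of $\cF(w_\nu(p),p)$ with $e_0$ and $e_1$. With the conventions $w_{-1}=w_*$ and $p_{-1}=p_*$, we require the following.
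\begin{itemize}
\item[(a)] $\|Q\cF(w_\nu(p),p)\|=O(N_\nu^{-\infty})$, and each derivative of $w_\nu$ in $(\tau,s,p)$ is bounded by a power of $N_\nu$.
\item[(b)] $w_\nu-w_{\nu-1}=O(N_\nu^{-\infty})$ in $C^l(\T^2\times B')$, for every $l$.
\item[(c)] $\Phi_\nu$ vanishes on a smooth curve $p_\nu(\mu)$, $\mu\in I'$, which stays in the square, at distance at least $N_\nu^{-10}$ from its boundary. Moreover $p_\nu-p_{\nu-1}=O(N_\nu^{-\infty})$ in $C^1(I')$.
\end{itemize}
The constants will not depend on $\nu$, $\EE$ or $I'$. Indeed, for small $\EE$, (a) and (b) imply
\begin{equation}\label{ind}
\|w_\nu-w_*\|_{C^{r+1}(\T^2\times B')}\le1,\qquad\|Q\cF(w_\nu,p)\|\le N_{\nu+1}^{-30}.
\end{equation}
The constants in (a) at the next level will depend only on \eqref{ind}, and those in (b) and (c) only on the constants in (a).

For $\nu=0$ we take $B'=B$ and $w_0=\Pi_{N_0}w_*$. The three properties hold because $w_*$ is smooth and $\EE=e^{-N_0}$. Assume now that level $\nu$ has been constructed. Fix $I'\in\mathcal I_\nu$ and write $N=N_{\nu+1}$.

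\smallskip
\emph{Excision.} Divide $I'$ into equal intervals of length between $\frac12N^{-10}$ and $N^{-10}$. We keep such an interval $I''$ if it contains a point $\mu'$ at which
\[\|T_N(w_\nu(p_\nu(\mu')),p_\nu(\mu'))^{-1}\|_{L^2\to L^2}\le N^9 .\]
By Lemma \ref{measure}, the discarded intervals have total length at most $N^{-6}\le2N_\nu^{-2}|I'|$. Let $B''$ be the product of $I''$ with the square of half-side $C_*N^{-10}$ centered at the $(\omega,\kappa)$ component of $p_\nu(\mu')$. Then $B''\subset B'$ by (c). On $B''$ the operator $T_N=T_N(w_\nu(p),p)$ varies by $O(N^{-10}\log N)$, so its inverse is bounded by $2N^9$. Thus Lemma \ref{local} applies at every $p\in B''$.

\smallskip
\emph{The range equation.} Put $v_\nu=e_1+w_\nu$ and $\mathcal N(h)=\cG(v_\nu+h)-\cG(v_\nu)-D_v\cG(v_\nu)h$. For $h\in\cH_N$, the equation $\Pi_NQ\cF(w_\nu+h,p)=0$ is equivalent to
\begin{equation}\label{fixed}
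h=-T_N^{-1}\Pi_NQ\big(\cF(w_\nu,p)+\mathcal N(h)\big).
\end{equation}
By Proposition \ref{struct} and Bernstein's inequality,
\[\|\mathcal N(h)-\mathcal N(h')\|\le CN^4(\|h\|+\|h'\|)\|h-h'\|\]
in the ball $\|h\|\le N^{-17}$. In view of \eqref{ind} and Lemma \ref{local}, the right-hand side of \eqref{fixed} is a contraction of this ball, with ratio at most $N^{-1}$. Let $h$ be its fixed point and $w_{\nu+1}=w_\nu+h$. Then
\begin{equation}\label{incr}
\|h\|\le CN^{11}\|Q\cF(w_\nu,p)\|.
\end{equation}

We claim that $h$ is localized below $N^{3/4}$. Suppose that $h'$ belongs to the ball and is localized below $N^x$, with $x\ge\frac12$. Replacing $h'$ by $\Pi_{N^x}h'$ changes $\cG(v_\nu+h')$ and $D_v\cG(v_\nu)h'$ by $O(N^{-\infty})$. By Proposition \ref{struct}(3), these two functions are localized below $N^{x'}$ for every $x'>x$. The function $\cF(w_\nu,p)$ is localized below $N^{2/3}$ for the same reason. Now let $h_K$ be the $K$-th iterate of \eqref{fixed}, starting from $h_0=0$. Applying alternately this observation and Lemma \ref{local}, along an increasing sequence of exponents in $(\frac23,\frac34)$, we find that each $h_K$ is localized below $N^{3/4}$. Since $\|h-h_K\|\le N^{-K}$, the claim follows. Using the same observation once more, we obtain
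\[Q\cF(w_{\nu+1},p)=(1-\Pi_N)\cG(v_\nu+h,p)=O(N^{-\infty}).\]

The operator $T_N(w_{\nu+1},p)$ differs from $T_N$ by $O(N^{-13})$, so its inverse is bounded by $4N^9$. By the implicit function theorem, $w_{\nu+1}$ is smooth in $p$. Differentiating the truncated equation shows that each derivative in $p$ is bounded by a power of $N$. A derivative in $s$ costs a factor $N$, and the derivatives in $\tau$ are given by the equation itself. This proves (a). Property (b) follows from (a), \eqref{incr} and \eqref{interp}.

\smallskip
\emph{The bifurcation equation.} By (b), $\Phi_{\nu+1}-\Phi_\nu=O(N^{-\infty})$ in $C^1(B'')$. The matrices $\partial_{(\omega,\kappa)}\Phi_\nu$ stay close to a fixed invertible matrix, and $\Phi_\nu$ is bounded in $C^2$. Over $I''$, the curve $p_\nu$ stays at distance at least $2N^{-10}$ from the boundary of the new square. The implicit function theorem therefore gives (c).

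\smallskip
\emph{Passage to the limit.} The set $\mathcal C=\bigcap_\nu\bigcup_{I'\in\mathcal I_\nu}I'$ has measure at least $|I|\prod_\nu(1-2N_\nu^{-2})$, which tends to $|I|$ as $\EE\to0$. We remove from it the countably many endpoints of the intervals. For $\mu\in\mathcal C$, the sequence $p_\nu(\mu)$ converges, and $w_\nu(p_\nu(\mu))$ converges in $C^\infty(\T^2)$, by (a)--(c). The limit solves \eqref{F} and has the stated asymptotics.

By (H3), on each interval of $\mathcal I_\nu$ the ratio $c/\omega$ computed at $p_\nu(\mu)$ has derivative bounded away from zero. It differs from its limit by $O(N_{\nu+1}^{-\infty})$. So the limit can take a given value only on a fraction $O(N_\nu^{-1})$ of that interval. Letting $\nu\to\infty$, we see that $c/\omega$ is irrational for almost every $\mu\in\mathcal C$. These values of $\mu$ form the set $\mathcal C_\EE$.

It remains to exclude a rigid motion. Such a motion would fix the center of mass, which is the origin. As $\mathcal D(0)$ is not radial, we would have $\mathcal D(\tau)=e^{i\vartheta(\tau)}\mathcal D(0)$ with $\vartheta$ smooth. By \eqref{contour}, $\mathcal D(0)$ would be a V-state with angular velocity $c+\omega\vartheta'(\tau)$, for every $\tau$. A nonradial V-state has only one angular velocity, so $\vartheta'$ is constant. This constant vanishes, because $\mathcal D(\tau)$ stays $O(\EE)$-close to the nonradial domain $D_\mu$. Then $\rho$ does not depend on $\tau$, which contradicts $\langle\rho,e_1\rangle=\EE\|e_1\|_2^2$. \qed

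\subsection{Proof of Theorem \ref{main}}
We apply Theorem \ref{center} to the V-states of Proposition \ref{branch}. For the disc, the parameter $\mu$ is the amplitude $a$. For the annulus, $\mu=b$ and the amplitude is frozen. The constant speed parametrizations are real analytic in all the variables, so the operators $A_\mu$ depend analytically on the parameters. Let $n$ be a large multiple of $m$. We take
\[e_0=e^{(m)}\cos ms,\qquad e_1=e^{(n)}\cos(ns-\tau),\qquad\omega^0=n(\Omega_n^+-\Omega_m^+)>0,\]
evaluated at $b_0$ in the case of the annulus.

\smallskip
\emph{Verification of {\rm(H1)} and {\rm(H2)}.} At $a=0$ and $\omega=\omega^0$, the operator $T_0$ acts on the mode $\cos(ks-\ell\tau)$, where $k\in m\Z\setminus\{0\}$ and $\ell\ge0$, as the matrix $\omega^{-1}\mathbf A_{|k|}(\Omega_m^++\ell\omega/k)$. This matrix is singular exactly when
\begin{equation}\label{res}
k\big(\Omega_{|k|}^\pm-\Omega_m^+\big)=\ell\omega^0 .
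\end{equation}
For the sign $+$ and $\ell\le1$, monotonicity leaves only the modes of $e_0$ and $e_1$. For $\ell\geq2$, Lemma \ref{prime} excludes \eqref{res} in the case of the disc. For the annulus, both sides of \eqref{res} are analytic in $b\in(0,b_m)$. As $b\to0$ we have $\Omega_k^+\to S_k$ and $\Omega_k^-\to-\infty$. By Lemma \ref{prime} again, none of the remaining relations holds identically. We exclude the countably many $b_0$ at which one of them holds, for some large $n$. In both cases, every time block of $QT_0Q$ is then invertible at $a=0$.

The blocks $\ell=0$ and $\ell=1$ remain invertible nearby, so $\Phi_*$ is defined and analytic for small $a$. Its component along $e_1$ does not depend on $\kappa$. At $a=0$, $\omega=\omega^0$, this component vanishes, and its derivative in $\omega$ is $-\langle\varsigma e_1,e_1\rangle/(n\omega^0)\neq0$. Its zeros define an analytic function $\omega_*$ of $a$, or of $(a,b)$. The component along $e_0$ is linear in $\kappa$. Since $g_\mu=-a\varsigma e_0+O(a^2)$ and $A_\mu e_0=O(a)$, it equals
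\[-\kappa\omega^{-1}\big(a\langle\varsigma e_0,e_0\rangle+O(a^2)\big).\]
Hence (H2) holds for small $a\ne0$, with $\omega_0=\omega_*$.

At $\omega=\omega_*$, each block $\ell\ge2$ is an analytic family of Fredholm operators of index zero, defined on an interval of values of $a$ which does not depend on $\ell$. It is invertible at $a=0$, hence outside a discrete set. Therefore (H1) holds for all small $a$ outside a countable set.

\smallskip
\emph{Verification of {\rm(H3)} for the annulus.} At $a=0$ we have $P_1=1$, $P_2=b$ and, by \eqref{Om},
\[\omega_*=n\big(S_n-S_m+x_m(b)-x_n(b)\big).\]
Recall that $x_m'>0$, and note that $x_n\to0$ in $C^1_{\rm loc}$ as $n\to\infty$. For large $n$, both $\omega_*$ and $b\omega_*$ thus have positive derivative at $b_0$. Moreover $(\Omega_m^+)'<0$, while $\omega_*'/\omega_*\to0$ as $n\to\infty$. So $(\Omega/\omega_*)'\ne0$. These inequalities persist for small $a$.

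\smallskip
\emph{Verification of {\rm(H3)} for the disc.} The constant speed parametrization of $\partial D_a$ satisfies
\[z=e^{is}\Big(1+a\cos ms-\frac{ia}m\sin ms\Big)+O(a^2),\qquad P=1+O(a^2).\]
By \eqref{A}, we have $PA_a=\sigma(D_s)+U_a-\mathcal K_a$, where
\[
\mathcal K_ah(s)=\frac1{2\pi}\int_\T\frac{PK(s,s')-1}{|e^{is}-e^{is'}|}h(s')\,ds',\qquad U_a=PV+\mathcal K_a1 .
\]
The function $PK-1$ is symmetric and vanishes on the diagonal, so it vanishes there to second order. Hence the matrix elements of $\mathcal K_a$ with indices $n+O(1)$ are $O(n^{-2})$, and so are their derivatives in $a$. By rotation invariance of the disc, the first variation of $PA_a$ couples the frequency $k$ only to $k\pm m$. In particular $\partial_aU_a|_{a=0}=u_1\cos ms$. We now show that $u_1\neq0$.

Since $\Psi$ is constant on $\partial D_a$, tangential variations of the curve do not affect $G$. The dilation $\delta z=z$ therefore gives
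\[A_a(z\cdot\nn)=-\psi-\Omega|z|^2=\mathrm{const}-\Omega|z|^2/2 .\]
We have $z\cdot\nn=1+a\cos ms+O(a^2)$, $A_a1=V$, and $A_a\cos ms=O(a)\,$ with $A_0\cos ms=0$. It follows that $\partial_aV|_{a=0}=-S_m\cos ms$. Next, the expansion of $z$ yields
\[
\partial_aK(s,s+\eta)|_{a=0}=-\cos\Big(ms+\frac{m\eta}2\Big)\,\gamma(\eta),\qquad\gamma(\eta)=\cos\frac{m\eta}2-\frac1m\sin\frac{m\eta}2\cot\frac\eta2 .
\]
We use the identities
\[
\gamma(\eta)\cos\frac{m\eta}2=\frac1m\sum_{k=1}^{m-1}(1-\cos k\eta)-\frac{m-1}{2m}(1-\cos m\eta),\qquad\sum_{k=1}^{m-1}\sigma(k)=\Big(m-\frac12\Big)\sigma(m)-\frac m\pi .
\]
They give $\partial_a\mathcal K_a1|_{a=0}=-\frac12S_m\cos ms$. Altogether, $u_1=-\frac32S_m\ne0$.

The number $P\omega_*$ is the eigenvalue of $D_s(PA_a)$ which continues the simple eigenvalue $f(n)$, where $f(k)=k(\sigma(k)-\sigma(m))$. Let $u_2$ be the mean of the coefficient of $a^2$ in $U_a$; it does not depend on $n$. Second order perturbation theory gives $P\omega_*=f(n)+\lambda_2a^2+O(a^3)$, with
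\[
\frac{\lambda_2}n=u_2+\frac{u_1^2}4\sum_\pm\frac{n\pm m}{f(n)-f(n\pm m)}+O(n^{-1}).
\]
Put $\lambda=f'(n)=\frac1\pi\log n+O(1)$. Then $f(n\pm m)-f(n)=\pm m\lambda+\frac{m^2}{2\pi n}+O(n^{-2})$, and therefore
\[\frac{\lambda_2}n=u_2-\frac{u_1^2}{2\lambda}+O(\lambda^{-2}).\]
Whether or not $u_2$ vanishes, $\lambda_2\ne0$ for large $n$. Thus $(P\omega_*)'\ne0$ for small $a\ne0$. Finally, the coefficient of $a^2$ in $\log(P\omega_*)$ is $\lambda_2/f(n)$. It is nonzero and tends to zero as $n\to\infty$, whereas $P\Omega$ does not depend on $n$. So for large $n$ the analytic function $\Omega/\omega_*$ is not constant, and its derivative does not vanish for small $a\ne0$.

Theorem \ref{center} now gives (1) and (2). The last assertion of Theorem \ref{main} follows, since $a$ can be taken arbitrarily small, the admissible values of $b_0$ are dense in $(0,b_m)$, and $b_m\to1$. \qed

\end{document}
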